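\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{defi}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Sol}{\mathcal{N}}
\newcommand{\e}{\epsilon}
\newcommand{\ph}{\varphi}

\begin{document}

\title{Inverse scattering at fixed energy on surfaces with at least three Euclidean ends}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study inverse scattering at one fixed energy on surfaces with asymptotically Euclidean ends. In the plane, uniqueness fails even for Schwartz potentials and metrics, and the known uniqueness theorems on surfaces with Euclidean ends require super-exponential decay. We show that this obstruction disappears when there are at least three ends. In that case the scattering matrix at one energy determines the surface up to isometry, including its genus, among all rapidly decreasing perturbations of the Euclidean ends. On a given surface it distinguishes short range potentials whose difference decays at an explicit polynomial rate. No symmetry, smallness or analyticity is assumed. The proof uses the angular momenta in the ends as large parameters. They define bounded Carleman weights, which are harmonic in the core of the surface and constant beyond the turning point of the separated radial equation.

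\medskip
\noindent\textit{Keywords}. Inverse scattering, fixed energy, Euclidean ends, Carleman estimates, Riemann surfaces.

\noindent\textit{2020 Mathematics Subject Classification}. Primary 35R30, 81U40; Secondary 35P25, 58J50.
\end{abstract}

\tableofcontents

\section{Introduction. Statement of the main results.}

A surface with Euclidean ends consists of a compact core to which finitely many exteriors of planar discs are attached. A wave of fixed frequency sent in through one end comes out through all of them, and the scattering matrix records the outcome. We ask whether this matrix determines the surface, and a potential on it, when no exponential decay is assumed at infinity. We work in the following class.

\begin{defi}[Surfaces with Euclidean ends]
Let $(M,g)$ be a smooth, connected, oriented, complete surface. It has $N$ Euclidean ends if, outside a compact set, it is a disjoint union $\Omega_1\cup\dots\cup\Omega_N$, where each $\Omega_j$ has a positively oriented chart $x$ onto the exterior of a disc in $\R^2=\C$ in which $g-|dx|^2$ and all its derivatives are $O(|x|^{-\infty})$.
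\end{defi}

We write $\chi=2-2\,\mathrm{genus}(M)-N$ for the Euler characteristic, and $r\ge1$ for a smooth function equal to $|x|$ near infinity. A \emph{short range potential} is a real continuous function $V=O(r^{-1-\e})$, for some $0<\e<1$. We fix $k>0$ and set
$$H=-\Delta_g+V-k^2 .$$
With $D_p=\{2^p\le r<2^{p+1}\}$, $p\ge0$, the Agmon--H\"ormander spaces $\B$ and $\B^*$ have the norms
$$\|f\|_{\B}=\sum_p2^{p/2}\|f\|_{L^2(D_p)},\qquad \|u\|_{\B^*}=\sup_p2^{-p/2}\|u\|_{L^2(D_p)} .$$
We denote by $\B_0^*$ the closed subspace of $\B^*$ on which $2^{-p/2}\|u\|_{L^2(D_p)}\to0$, and we put $\Sol=\{u\in\B^*:Hu=0\}$. The following facts from the direct theory are classical. See \cite{Ka,AH} and \cite[Chapter XIV]{Ho} for the Euclidean space, and \cite{Me1,IS} for manifolds with ends.

\begin{thm}\label{Direct}
a) Each $u\in\Sol$ has unique asymptotic data $u_\pm\in L^2(S^1)^N$ such that, in the ends,
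$$u-r^{-1/2}\big(e^{-ikr}u_-+e^{ikr}u_+\big)\in\B^*_0 .$$
The map $u\mapsto u_-$ is a bijection from $\Sol$ onto $L^2(S^1)^N$. The scattering matrix is defined by $S(k)u_-=u_+$.

b) The outgoing resolvent $G:\B\to\B^*$ satisfies $HGf=f$, and $Gf$ has an expansion as in a) with no incoming term. Moreover $Gf\in\B_0^*$ if and only if $\int_M fu=0$ for all $u\in\Sol$.

c) A solution of $Hu=0$ near infinity in one end, which belongs to $\B_0^*$ there, vanishes near infinity in that end.
\end{thm}

The inverse problem at fixed energy is to recover $(M,g)$ or $V$ from $S(k)$ for a single $k$. We refer to \cite{Me2} for its geometric setting. In $\R^n$, $n\ge3$, exponentially decaying potentials are determined \cite{No2,UV}. In $\R^2$ this is true for small exponentially decaying potentials \cite{No1} and for compactly supported ones \cite{Bu}. For slower decay, one can recover asymptotic expansions at infinity in a number of cases \cite{JSB1,JSB2,WY}, but such expansions do not see Schwartz perturbations. In fact Grinevich and Novikov \cite{GN} constructed nonzero Schwartz potentials in $\R^2$ with the same scattering matrix at one energy as the zero potential.

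The closest result to ours is due to Guillarmou, Salo and Tzou \cite{GST}. On a known surface which is exactly Euclidean at infinity, they recover a $C^{1,\alpha}$ potential in two cases:
\begin{itemize}
\item $N\ge\max(2\,\mathrm{genus}+1,2)$ and $V=O(e^{-\gamma r})$ for all $\gamma>0$;
\item $N\ge\mathrm{genus}+1$ and $V=O(e^{-\gamma r^2})$ for all $\gamma>0$.
\end{itemize}
See \cite{PT} for magnetic potentials. For compact surfaces with boundary, the potential and then the surface itself were recovered in \cite{GT,CLT}. As far as we know, uniqueness without exponential decay has remained open on every surface with several Euclidean ends. We prove it when $N\ge3$, in any genus. A tilde marks the objects attached to a second surface or potential.

\begin{thm}\label{Main}
Let $(M,g)$ and $(\tilde M,\tilde g)$ be surfaces with $N\ge3$ Euclidean ends, and let $V,\tilde V$ be real continuous potentials which are $O(r^{-\infty})$. Assume that $S(k)=\tilde S(k)$ for one $k>0$. Then there is a conformal diffeomorphism $\Theta:M\to\tilde M$, with $\Theta(x)=x+O(r^{-\infty})$ in the charts of the ends, such that
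$$(k^2-V)\,g=\Theta^*\big((k^2-\tilde V)\,\tilde g\big).$$
In particular, if $V=\tilde V=0$, then $\Theta$ is an isometry.
\end{thm}

When the surface is known, a polynomial rate is enough.

\begin{thm}\label{Pot}
Let $(M,g)$ have $N\ge3$ Euclidean ends, and let $V,\tilde V$ be short range potentials such that
\begin{equation}\label{Decay}
\tilde V-V=O(r^{-\rho_j})\ \text{ in }\Omega_j,\qquad \rho_j>1,\qquad \sum_{j=1}^N(\rho_j-1)>2|\chi| .
\end{equation}
If $S(k)=\tilde S(k)$ for one $k>0$, then $V=\tilde V$.
\end{thm}

Some remarks are in order. First, the conformal freedom in Theorem \ref{Main} is unavoidable, since the equation $Hu=0$ only depends on the conformal class of $g$ and on the $2$-form $(k^2-V)\,dA_g$.

Second, both theorems are false for $N=1$. For potentials this is \cite{GN}. If $V$ is a small potential from that paper, the non-flat metric $(1-k^{-2}V)|dx|^2$ has the scattering matrix of the plane. For $N=2$ we recover the conformal structure (Proposition \ref{Conf}) but not the conformal factor.

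Third, on a surface of genus zero with three ends, Theorem \ref{Pot} applies to all potentials which are $O(r^{-\rho})$ with $\rho>5/3$. In genus zero $\rho=3$ works for every $N\ge3$. In any genus, (\ref{Decay}) holds for two short range potentials whose difference decays rapidly in just one end.

We now describe the method. Exponential decay is needed in \cite{GST} because the phases used there grow linearly or quadratically. We use instead harmonic functions $\tau\ph_a$ with $\ph_a\sim a_j\log r$ in $\Omega_j$. There $\tau a_j$ plays the part of an angular momentum, and the corresponding radial solution stops growing or decaying at the turning point $kr=\tau|a_j|$. This gives Carleman weights which are \emph{bounded} on $M$ for each $\tau$. Given a point $y$, we use them to construct a solution $h$ in the region $\ph_a>\ph_a(y)$, which measures the difference of the two problems at $y$. When $N\ge3$ there are two independent functions $\ph_a$, and these regions cover all but finitely many points. The remaining singularities are removable, and this forces $h=0$.

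Several ingredients are borrowed. Using the angular momentum as the spectral parameter at fixed energy goes back to Regge \cite{Re}, and was done on surfaces with two ends, through large momentum estimates of Bessel Green kernels, in \cite{DKN}. Carleman estimates with harmonic weights on surfaces come from \cite{GT,GST}. The function $h$ is an analogue of the difference between an ordinary and a mixed Green kernel, whose continuation is the main tool in the solution of the anisotropic Calder\'on problem \cite{OAI,CFKU}. Recovering a surface from its algebra of holomorphic functions is an idea of Belishev \cite{Bel}.

Section \ref{Weights} introduces the weights. Section \ref{Radial} treats the separated radial equation and proves the Carleman estimate. Theorems \ref{Pot} and \ref{Main} are proved, in this order, in Section \ref{IP}. Section \ref{Open} discusses what remains open.

\section{Harmonic functions and weights on surfaces with Euclidean ends}\label{Weights}

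Multiplying $g$ by $k^2$, we assume from now on that $k=1$. We also assume $N\ge2$, so that $\chi\le0$. The parameter $\tau$ is always large, and the constants in $\lesssim$ and $\asymp$ do not depend on it. We fix a smooth function $\psi$ with $\psi=0$ on $(-\infty,1]$ and $\psi=1$ on $[2,\infty)$, and we put $\psi_R=\psi(r/R)$.

In the variable $1/x$, the conformal class of $g$ extends smoothly to the origin, where its Beltrami coefficient vanishes to infinite order. Hence $M$ is a compact Riemann surface $X$ with $N$ points $p_j$ removed. For $a\in\R^N$ with $\sum a_j=0$, there is a harmonic function $\ph_a$ on $M$, unique up to a constant, with $\ph_a=a_j\log r+O(1)$ in $\Omega_j$. We call such an $a$ \emph{admissible} if none of its entries is zero.

Let $a$ be admissible and $\ph=\ph_a$. The form $dF=2\partial\ph$ is meromorphic on $X$, so $\ph$ has finitely many critical points. Near $p_j$, the function $\exp(F/a_j)$ is single valued and has a simple pole. A constant multiple of it is a holomorphic coordinate $\zeta_j$ such that
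\begin{equation}\label{zeta}
\ph=a_j\log|\zeta_j|+c_j,\qquad \zeta_j\sim x+b_0+b_1x^{-1}+\cdots .
\end{equation}
The expansion may be differentiated. It contains no power of $\bar x$ because the Beltrami coefficient is flat. Thus $g=\lambda|d\zeta_j|^2$ with $\lambda=1+O(r^{-2})$, and
\begin{equation}\label{Hzeta}
\lambda H=-\Delta_\zeta-1+V',\qquad V'=1-\lambda+\lambda V .
\end{equation}

For $\nu\ge0$ let $\sigma_\nu(t)=\int_t^\infty\sqrt{(\nu^2-s^2)_+}\,\frac{ds}{s}$. For $\nu>0$ we set
$$E_\nu(t)=(2\nu/e)^\nu e^{-\sigma_\nu(t)},\qquad E_{-\nu}=1/E_\nu .$$
The function $E_\nu$ is monotone, and it is constant for $t\ge|\nu|$. For $t\le\nu$ one has $\sigma_\nu(t)=\nu\log\frac{\nu+\sqrt{\nu^2-t^2}}{t}-\sqrt{\nu^2-t^2}$. It follows that
\begin{equation}\label{Eprop}
\begin{gathered}
|t\partial_t\log E_\nu|\le|\nu|,\qquad \partial_\nu\log E_\nu(t)=\log\min(t,|\nu|)+O(1),\\
E_\nu(t)=t^\nu e^{O(t^2/|\nu|)}\quad\text{for }t\le|\nu| .
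\end{gathered}
\end{equation}

\begin{defi}[Weights]
Fix $R_0$ so large that the $\zeta_j$ are defined, $|\zeta_j|>1$ and $d\ph\neq0$ for $r\ge R_0$. For $s\in\R^N$ we put
$$\E_{\tau a,s}=e^{\tau\ph}\ \text{ on }\{r<R_0\},\qquad \E_{\tau a,s}=e^{\tau c_j}E_{\tau a_j+s_j}(|\zeta_j|)\ \text{ on }\Omega_j\cap\{r\ge R_0\} .$$
For such a weight $\E$, and with $\tau_p=\tau+2^p$, we define
$$\|f\|_\E=\sum_p2^p\tau_p^{-1/2}\|f/\E\|_{L^2(D_p)},\qquad \|u\|_\E^*=\sup_p2^{-p}\tau_p^{1/2}\|u/\E\|_{L^2(D_p)} .$$
\end{defi}

For fixed $\tau$ these are equivalent norms on $\B$ and $\B^*$. The dual of $\|\cdot\|_\E$ is $\|\cdot\|^*_{1/\E}$, and $1/\E_{\tau a,s}=\E_{-\tau a,-s}$. By (\ref{Eprop}), $\E_{\tau a,s}\asymp e^{\tau\ph}$ on compact sets, and in $\Omega_j$
\begin{equation}\label{Ratio}
\begin{gathered}
\E_{\tau a,s}\asymp r^{s_j}e^{\tau\ph}\quad (r\lesssim\sqrt\tau),\\
\frac{\E_{\tau'a,s'}}{\E_{\tau a,s}}\asymp\min(r,\tau)^{(\tau'-\tau)a_j+s_j'-s_j}\quad(|\tau'-\tau|\le1).
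\end{gathered}
\end{equation}
In $D_p$ the weight is comparable to a constant on discs of radius $\asymp2^p/\tau_p$. Summing the interior elliptic estimates on such discs gives, for $i=1,2$,
\begin{equation}\label{Interior}
\|\nabla^iw/\E\|_{L^2(D_p)}\lesssim\Big(\frac{\tau_p}{2^p}\Big)^i\Big(\|w/\E\|_{L^2(D_p')}+\Big(\frac{2^p}{\tau_p}\Big)^2\|Hw/\E\|_{L^2(D_p')}\Big),
\end{equation}
where $D_p'=D_{p-1}\cup D_p\cup D_{p+1}$. The same estimate holds, with $p=0$, between any fixed compact set and a neighbourhood of it.

\section{The separated radial ODE and the Carleman estimate}\label{Radial}

\subsection{Estimates for large angular momentum}

We first treat an exactly Euclidean end. In the next lemma the norms are formed with $r=|\zeta|$, $\tau=|\nu|$ and the weight $E_\nu(|\zeta|)$.

\begin{lemma}\label{End}
For all real $\nu$ with $|\nu|$ large, and all $w\in C_c^\infty(\{|\zeta|>1\})$,
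$$\|w\|^*_{E_\nu}\lesssim\|(\Delta_\zeta+1)w\|_{E_\nu}.$$
\end{lemma}

\begin{proof}
Write $\zeta=te^{i\theta}$ and $f=t^2(\Delta_\zeta+1)w$. The Fourier coefficients of index $\pm m$, $m\ge0$, satisfy the Bessel equation
\begin{equation}\label{ODE}
(t\partial_t)^2w_m+(t^2-m^2)w_m=f_m .
\end{equation}
The uniform Airy asymptotics \cite[Chapter 11, \S10]{Ol} give, for $t\ge1$,
\begin{equation}\label{Bessel}
|J_m|\lesssim\alpha_me^{-\sigma_m},\qquad|Y_m|\lesssim\alpha_me^{\sigma_m},\qquad\alpha_m(t)=\big(|t^2-m^2|+m^{4/3}\big)^{-1/4}.
\end{equation}
With $I_p=[2^p,2^{p+1})$, we have
\begin{equation}\label{alpha}
\alpha_m\le1,\qquad\int_{I_p}\alpha_m^2\,\frac{dt}t\lesssim\frac1{m+2^p}.
\end{equation}

Since $w_m$ has compact support, $w_m(t)=\int K_m(t,t')f_m(t')\,dt'/t'$ for \emph{any} Green kernel $K_m$ of (\ref{ODE}). If $m\ge|\nu|$, we take
$$K_m=\frac\pi2J_m(\min(t,t'))\,Y_m(\max(t,t')).$$
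If $m<|\nu|$, we take the Volterra kernel $\pm\frac\pi2\big(J_m(t)Y_m(t')-Y_m(t)J_m(t')\big)$, supported in $t'<t$ when $\nu>0$ and in $t'>t$ when $\nu<0$. The quantity $d_m=|\sigma_m(t)-\sigma_m(t')|$ is nondecreasing in $m$. So in both cases
\begin{equation}\label{Kernel}
|K_m(t,t')|\,\frac{E_\nu(t')}{E_\nu(t)}\lesssim\alpha_m(t)\alpha_m(t')\,e^{-|d_m-d_{|\nu|}|}.
\end{equation}

We claim that the right side is the kernel of an operator from $L^2(I_q,dt/t)$ to $L^2(I_p,dt/t)$ of norm $\lesssim(\tau_p\tau_q)^{-1/2}$, uniformly in $m$. If $m\ge\tau/2$, or if $2^p,2^q\ge\tau/16$, the Hilbert--Schmidt norm satisfies this bound by (\ref{alpha}). By symmetry, there remains the case $m<\tau/2$ and $2^p<\tau/16$. For $s\le\tau/2$ we then have $\sqrt{\tau^2-s^2}-\sqrt{(m^2-s^2)_+}\ge\tau/3$.
\begin{itemize}
\item If $2^q\le\tau/4$, the kernel is at most $e^{-\frac\tau3|\log(t/t')|}$, and Schur's test gives $O(1/\tau)$.
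\item If $2^q>\tau/4$, then $t<\tau/8$ and $t'>\tau/4$. The exponential in (\ref{Kernel}) is at most $2^{-\tau/3}$, so the Hilbert--Schmidt norm is $O(2^{-\tau/3}2^{-q/2})$.
\end{itemize}
This proves the claim. Plancherel's theorem in $\theta$ and summation over $q$ give the lemma.
\end{proof}

\subsection{The global estimate}

We put $\vartheta=r|d\ph|+\tau^{-1}$. Away from the critical points of $\ph$, we have $\vartheta\asymp1$.

\begin{prop}\label{Carleman}
Let $a$ be admissible, let $\sum s_j<\chi$, and put $\E=\E_{\tau a,s}$. For $\tau$ large,
$$\|\vartheta w\|_\E^*\lesssim\|Hw\|_\E\qquad\text{for all }w\in\B_0^*\text{ with }Hw\in\B .$$
\end{prop}

\begin{proof}
For fixed $\tau$, (\ref{Interior}) gives $\nabla w\in\B_0^*$. Hence $[H,\psi_R]w\to0$ in $\B$ as $R\to\infty$. We may therefore assume that $w$ is real, smooth and compactly supported.

\emph{Step 1: the core.} Let $K$ be the Gauss curvature and $\Psi$ a smooth real function. In a chart where $g=e^{2\sigma}|dz|^2$, put $f=\partial_zw$ and $\Xi=\Psi-\sigma$. An integration by parts gives the Bochner identity
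$$\int|\partial_{\bar z}f|^2e^{2\Xi}=\int|\partial_zf+2f\partial_z\Xi|^2e^{2\Xi}+2\int(\partial_z\partial_{\bar z}\Xi)|f|^2e^{2\Xi}.$$
Its three densities are independent of the chart, and it holds globally. It implies
\begin{equation}\label{Bochner}
\int_Me^{2\Psi}|\Delta_gw|^2\ge2\int_M(\Delta_g\Psi+K)\,e^{2\Psi}|\nabla w|^2 .
\end{equation}

Choose $\eta>0$ so that $s_j'=s_j+\eta$ still satisfies $\sum s'_j<\chi$. Let $\beta_0$ be smooth and equal to $(1-s_j')\log|\zeta_j|$ near $p_j$. By the Gauss--Bonnet formula,
$$\int_M(\Delta_g\beta_0+K)=2\pi\sum(1-s_j')+2\pi(\chi-N)=2\pi\Big(\chi-\sum s_j'\Big)>0 .$$
Take a rapidly decreasing $\kappa>0$ with the same integral. Solving a Poisson equation on $X$, we find $\beta$ with $\beta-\beta_0$ bounded and $\Delta_g\beta+K=\kappa$. Note that $e^\beta\asymp r^{1-s_j'}$ in $\Omega_j$.

Let $R\ge16R_0$, and set
$$w_1=(1-\psi_R)w,\qquad v_1=e^{-\tau\ph}w_1,\qquad Q=\|e^{\beta-\tau\ph}\Delta_gw_1\|_{L^2}.$$
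Below, $C$ denotes constants independent of $R$, and $\tau$ is large in terms of $R$. We apply (\ref{Bochner}) to $w_1$ with $\Psi=\beta-\tau\ph$. Since $\ph$ is harmonic, $\|e^{-\tau\ph}\nabla w_1\|^2=\|\nabla v_1\|^2+\tau^2\||d\ph|v_1\|^2$. We obtain
\begin{equation}\label{Core}
\|e^{-\tau\ph}\nabla w\|_{L^2(r\le2R_0)}\le CQ,\qquad\|\nabla v_1\|_{L^2}+\tau\||d\ph|v_1\|_{L^2}\le C_RQ .
\end{equation}
The critical set of $\ph$ has measure zero. So the second inequality and the compactness of $H^1\subset L^2$ on $\{r\le2R\}$ imply
\begin{equation}\label{Small}
\|v_1\|_{L^2}\le\e_R(\tau)\,Q,\qquad\e_R(\tau)\to0\quad(\tau\to\infty).
\end{equation}

\emph{Step 2: gluing.} Let $w_2=\psi_{R_0}w$. We have
$$\Delta_gw_1=-(1-\psi_R)Hw+(V-1)w_1-[\Delta_g,\psi_R]w .$$
The contribution of the second term to $Q$ is absorbed by (\ref{Small}). Near the support of the third term $w=w_2$, and we use (\ref{Ratio}) and (\ref{Interior}). This gives
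\begin{equation}\label{Qest}
\tau^{-1/2}Q\le C_R\|Hw\|_\E+CR^{-\eta}\|w_2\|_\E^* .
\end{equation}

Next we apply Lemma \ref{End} to $w_2$ in each coordinate $\zeta_j$, with $\nu=\tau a_j+s_j$. The term $V'$ in (\ref{Hzeta}) is absorbed, because
$$\|V'w_2\|_\E\lesssim\sum_p2^{p(1-\e)}\tau_p^{-1}\|w_2\|_\E^*\lesssim\tau^{-\e}\|w_2\|_\E^* .$$
The commutator $[\Delta_g,\psi_{R_0}]w$ is controlled by the first inequality of (\ref{Core}) and by (\ref{Small}). Hence
$$\|w_2\|_\E^*\le C\|Hw\|_\E+C\tau^{-1/2}Q .$$
We now fix $R$ large. Together with (\ref{Qest}), this yields $\|w_2\|^*_\E+\tau^{-1/2}Q\lesssim\|Hw\|_\E$. Finally, (\ref{Core}) and (\ref{Small}) bound $\tau^{1/2}\|\vartheta v_1\|_{L^2}$ by a multiple of $\tau^{-1/2}Q$, which completes the proof.
\end{proof}

We shall use two consequences. The first one follows from the Hahn--Banach theorem and Proposition \ref{Carleman} for the weight $1/\E$.

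\begin{coro}\label{Solve}
Let $a$ be admissible, let $\sum s_j>|\chi|$, and put $\E=\E_{\tau a,s}$. For $\tau$ large and $f\in\B$, there is $u\in\B^*$ with $Hu=f$ and $\|u\|^*_\E\lesssim\|f/\vartheta\|_\E$.
\end{coro}

\begin{coro}\label{Point}
In the setting of Proposition \ref{Carleman}, every point where $d\ph\ne0$ has a neighbourhood, independent of $\tau$, on which
$$|w|\lesssim\tau^{-1/2}(\log\tau)^{1/2}\,e^{\tau\ph}\,\|Hw\|_\E .$$
\end{coro}

\begin{proof}
We use a holomorphic coordinate $z_1+iz_2$ with $\ph=z_1$. Let $v$ be the product of $e^{-\tau\ph}w$ with a cutoff supported near the point. The operator $e^{-\tau z_1}\Delta e^{\tau z_1}$ has Faddeev's symbol $P(\xi)=\tau^2-|\xi|^2+2i\tau\xi_1$. Proposition \ref{Carleman} and (\ref{Interior}) give
$$\|(|P|+\tau)\hat v\|_{L^2}\lesssim\tau^{1/2}\|Hw\|_\E .$$
We have $|P|\gtrsim|\xi|^2$ for $|\xi|\ge2\tau$, and $|P|\gtrsim\tau\,\mathrm{dist}(\xi,\{(0,\pm\tau)\})$ otherwise. Thus $\int(|P|+\tau)^{-2}d\xi\lesssim\tau^{-2}\log\tau$. The Cauchy--Schwarz inequality bounds $\|\hat v\|_{L^1}$, and the corollary follows.
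\end{proof}

\section{The inverse problem at fixed energy}\label{IP}

By Theorem \ref{Direct} a), the equality $S(k)=\tilde S(k)$ provides a linear map
\begin{equation}\label{Corr}
\Sol\ni u\longmapsto\tilde u\in\tilde\Sol,\qquad\tilde u-u\in\B_0^*\ \text{ in the ends}.
\end{equation}
This is the only form in which we use the hypothesis.

\subsection{The inverse problem for the potential}

Theorem \ref{Pot} is contained in the following statement.

\begin{prop}\label{PropPot}
Let $N\ge3$, and let $V,\tilde V$ be short range potentials on the same surface which satisfy (\ref{Decay}). If there is a linear map (\ref{Corr}), then $V=\tilde V$.
\end{prop}

\begin{proof}
Put $W=\tilde V-V$. By (\ref{Decay}) we can choose $\delta\in\R^N$ with $0<2\delta_j<\rho_j-1$ and $\sum\delta_j>|\chi|$.

Since $N\ge3$, there are two linearly independent admissible vectors $a^1,a^2$. Let $\Pi$ be the plane they span. Its admissible elements form the complement of finitely many lines. The map $\Phi=(\ph_{a^1},\ph_{a^2}):M\to\R^2$ is proper and real analytic. Its Jacobian does not vanish identically. Otherwise the meromorphic function $\partial\ph_{a^1}/\partial\ph_{a^2}$ would be real, hence constant, and $a^1,a^2$ would be proportional. By Sard's theorem, $\Phi(y)$ is a regular value for almost every $y\in M$.

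We fix such a point $y$ and normalize all the $\ph_a$, $a\in\Pi$, by $\ph_a(y)=0$. The set $Z=\Phi^{-1}(0)$ is finite, and $d\ph_a\neq0$ on $Z$ for every nonzero $a\in\Pi$. We shall prove that the linear form
$$\ell(u)=\tilde u(y)-u(y),\qquad u\in\Sol,$$
vanishes.

\emph{Step 1: representations of $\ell$.} Let $a\in\Pi$ be admissible. We have $\tilde u-u\in\B_0^*$ and $\tilde H(\tilde u-u)=-Wu\in\B$. Corollary \ref{Point} for $\tilde H$ gives
$$|\ell(u)|\lesssim\tau^{-1/2}(\log\tau)^{1/2}\,\|Wu\|_{\E_{\tau a,-\delta}} .$$
By the Hahn--Banach theorem, there is $\gamma_\tau\in\B^*$ such that $f_\tau=W\gamma_\tau\in\B$ satisfies
\begin{equation}\label{Rep}
\ell(u)=\int_Mf_\tau u\quad(u\in\Sol),\qquad\|\gamma_\tau\|^*_{\E_{-\tau a,\delta}}\lesssim\tau^{-1/2}(\log\tau)^{1/2}.
\end{equation}

Put $\F_\tau=\E_{-\tau a,-\delta}$. Fix $0<\mu<1$ so small that $\theta_j=2\delta_j+\mu|a_j|<\rho_j-1$ for all $j$. If $|\tau'-\tau|\le\mu$, then (\ref{Ratio}) and (\ref{Rep}) give
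\begin{equation}\label{Gain}
\|f_{\tau'}\|_{\F_\tau}\lesssim\tau^{-1/2}(\log\tau)^{1/2}\sum_{j,p}\frac{2^{p(2-\rho_j)}\min(2^p,\tau)^{\theta_j}}{\tau+2^p}\lesssim\tau^{-1/2-\e'}
\end{equation}
for some $\e'>0$.

Let $f_*$ be one of the functions $f_\tau$, for one choice of $a$ and $\tau$. For any other choice, $f_\tau-f_*$ annihilates $\Sol$. By Theorem \ref{Direct} b),
\begin{equation}\label{Same}
Gf_\tau-Gf_*\in\B_0^* .
\end{equation}

\emph{Step 2: the limit $\tau\to\infty$.} Let $\tau$ run through the sequence $T+n\mu$, $n\ge0$, with $T$ large. Put $d_\tau=Gf_{\tau+\mu}-Gf_\tau\in\B_0^*$. We apply Proposition \ref{Carleman} and Corollary \ref{Point} to $d_\tau$, now for $H$ and with the weight $\F_\tau$. By (\ref{Gain}),
\begin{equation}\label{dtau}
\|\vartheta d_\tau\|_{\F_\tau}^*\lesssim\tau^{-1/2-\e'},\qquad|d_\tau|\lesssim\tau^{-1-\e'}(\log\tau)^{1/2}e^{-\tau\ph_a}\ \text{ near }Z .
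\end{equation}

On compact subsets of $U_a=\{\ph_a>0\}$, the weight $\F_\tau$ is exponentially small. Therefore $Gf_\tau$ converges in $L^2_{\rm loc}(U_a)$ to a function $h^a$, while $f_\tau\to0$ there by (\ref{Gain}). Thus $Hh^a=0$ in $U_a$.

If $a_j>0$, then $\F_\tau$ is a nonincreasing function of $|\zeta_j|$ in $\Omega_j$. So $\F_\tau\lesssim e^{-\tau}$ in a fixed neighbourhood of $p_j$, where the series $\sum d_\tau$ then converges in $\B^*$. Since $\B_0^*$ is closed, (\ref{Same}) gives
\begin{equation}\label{Far}
h^a-Gf_*\in\B_0^*\quad\text{near every }p_j\text{ with }a_j>0 .
\end{equation}
Finally, the second bound in (\ref{dtau}) is summable on $U_a$, and $Gf_T\in H^2_{\rm loc}$ is continuous. Hence $h^a$ is \emph{bounded} on the intersection of $U_a$ with a neighbourhood of $Z$.

\emph{Step 3: the functions $h^a$ agree.} Let $z\in M\setminus Z$. The set $\Pi_z=\{a\in\Pi:\ph_a(z)>0\}$ is an open half-plane. Take $a\in\Pi_z$, admissible or not. The function $\ph_a$ extends harmonically across the $p_j$ with $a_j=0$, and it tends to $-\infty$ at those with $a_j<0$. By the maximum principle, the component of $U_a$ containing $z$ contains a punctured neighbourhood of some $p_j$ with $a_j>0$.

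We join $z$ to this neighbourhood by a path in $U_a$. For all $b\in\Pi$ close to $a$, we have $b_j>0$, and $U_b$ contains the path together with a fixed punctured neighbourhood of $p_j$. Let $b,b'$ be two such vectors which are admissible. By (\ref{Far}) and Theorem \ref{Direct} c), $h^b=h^{b'}$ near $p_j$. By unique continuation along the path, $h^b=h^{b'}$ near $z$.

Since $\Pi_z$ is connected and the admissible vectors are dense in it, the germ of $h^b$ at $z$ is the same for all admissible $b\in\Pi_z$. The functions $h^a$ thus define one solution $h$ of $Hh=0$ on $M\setminus Z$.

\emph{Step 4: conclusion.} The four sets $U_{\pm a^1},U_{\pm a^2}$ cover $M\setminus Z$, so $h$ is bounded near $Z$. An isolated singularity of a bounded solution is removable. Hence $Hh=0$ on $M$.

By (\ref{Far}) for $\pm a^1$, we have $h-Gf_*\in\B_0^*$. So $h$ is an element of $\Sol$ with no incoming term, and $h=0$ by Theorem \ref{Direct} a). Then $Gf_*\in\B_0^*$, and $\ell=0$ by Theorem \ref{Direct} b).

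As $y$ was almost any point, $\tilde u=u$ for every $u\in\Sol$, and therefore $Wu=0$. A nonzero solution vanishes on no open set. Hence $W=0$.
\end{proof}

\subsection{Reduction to a common coordinate at infinity}

We turn to two different surfaces. Our aim is the following result, which only needs two ends.

\begin{prop}\label{Conf}
Under the hypotheses of Theorem \ref{Main}, but with $N\ge2$, there is a biholomorphism $\Theta:M\to\tilde M$ such that $\Theta(x)-x$ and all its derivatives are $O(r^{-\infty})$ in the ends.
\end{prop}

We fix an admissible $a\in\Z^N$, and $\tau$ is now an integer. Let $\ph,\zeta_j,c_j$ and $\tilde\ph,\tilde\zeta_j,\tilde c_j$ be as in (\ref{zeta}), for this same $a$. Adding a constant to $\tilde\ph$, we arrange that $\max_j(c_j-\tilde c_j)=0$. We put $J=\{j:c_j=\tilde c_j\}$. We define $l_j\in\{1,2,\dots,\infty\}$ by
$$\zeta_j/\tilde\zeta_j=1+\beta_jx^{-l_j}+O(r^{-l_j-1}),\qquad\beta_j\ne0,$$
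with $l_j=\infty$ if the two expansions in (\ref{zeta}) coincide.

For $u\in\Sol$ and $v\in\tilde\Sol$, let $\omega_j(u,v)$ be the flux $\oint(\tilde u\,\partial_nv-v\,\partial_n\tilde u)$ through a large circle in $\tilde\Omega_j$. Green's formula on $\tilde M$ gives
\begin{equation}\label{Green}
\sum_j\omega_j(u,v)=0 .
\end{equation}
With Euclidean gradients in the chart $x$, we also set
$$\omega_j^R(u,v)=\int_{\Omega_j}(u\nabla v-v\nabla u)\cdot\nabla\psi_R\,dx .$$
Since $\tilde u-u$ and its gradient lie in $\B_0^*$, we have $\omega_j^R\to\omega_j$ as $R\to\infty$.

We say that a family $u=u_\tau$ has \emph{type $(a,s)$} if $\|u\|_\E^*+\tau^{-1}\|Hu\|_\E\lesssim\tau^{1/2}$ for $\E=\E_{\tau a,s}$. By (\ref{Interior}), this implies
\begin{equation}\label{Type}
\|u/\E\|_{L^2(D_p)}\lesssim2^p(\tau/\tau_p)^{1/2},\qquad\|\nabla u/\E\|_{L^2(D_p)}\lesssim(\tau\tau_p)^{1/2}.
\end{equation}

\begin{lemma}\label{Flux}
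Let $u$ have type $(a,s)$ on $M$, and let $v$ have type $(-a,s')$ on $\tilde M$. Let $R=\tau^{1/l}$, where $l$ is an integer with $1\le l\le l_j$. Then
$$|\omega_j^R(u,v)|\lesssim\tau R^{s_j+s_j'}e^{\tau(c_j-\tilde c_j)} .$$
If $u\in\Sol$ and $v\in\tilde\Sol$, then also $\omega_j(u,v)-\omega_j^R(u,v)=O(\tau^{-\infty})\,e^{\tau(c_j-\tilde c_j)}$.
\end{lemma}

\begin{proof}
For $r\ge R$ we have $\tau\log|\zeta_j/\tilde\zeta_j|=O(1)$. By (\ref{Eprop}), the product of the two weights is then $\asymp e^{\tau(c_j-\tilde c_j)}\min(r,\tau)^{s_j+s_j'}$. The first bound follows from (\ref{Type}).

For solutions, $\omega_j-\omega_j^R=\int\psi_R\,(u\Delta_xv-v\Delta_xu)\,dx$. Here $(\Delta_x+1)u$ is a combination of $u,\nabla u,\nabla^2u$ with coefficients $O(r^{-\infty})$, and the same holds for $v$. Since $r\ge\tau^{1/l}$ on the domain of integration, (\ref{Interior}) gives the second bound.
\end{proof}

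\begin{lemma}\label{Jets}
For every $j\in J$ we have $l_j=\infty$.
\end{lemma}

\begin{proof}
Suppose that $j\in J$ and $l=l_j<\infty$. Adding the same constant to $\ph$ and $\tilde\ph$, we may assume $c_j=\tilde c_j=0$. We drop the index $j$ from $\zeta_j,\tilde\zeta_j,\beta_j$. For integers $m>0$ and $\zeta=te^{i\theta}$, let
$$Z_m(\zeta)=2^mm!\,J_m(t)e^{im\theta},\qquad Z_{-m}(\zeta)=-\frac{\pi}{2^m(m-1)!}\,Y_m(t)e^{-im\theta}.$$
These functions solve $(\Delta_\zeta+1)Z=0$. By (\ref{Bessel}) and Stirling's formula, $|Z_n|\lesssim|n|^{1/2}\alpha_{|n|}E_n$.

Put $n=\tau a_j$ and $L=1+\max(|\chi|,|\tilde\chi|)$. Let $P=ql$, where $q>2L$ is a fixed integer to be chosen. We set $u_0=\psi_{R_0}Z_{n+P}(\zeta)$ and $v_0=\psi_{R_0}Z_{-n}(\tilde\zeta)$ in the $j$-th ends, and $u_0=v_0=0$ elsewhere.

Take $s_j=P-\frac12$ and $s_i=L$ for $i\ne j$. Then $\|Hu_0/\vartheta\|_{\E_{\tau a,s}}\lesssim\tau^{1/2}$. Indeed, the commutator with $\psi_{R_0}$ contributes $O(\tau^{1/2})$. By (\ref{alpha}) and (\ref{Ratio}), the term $V'=O(r^{-2})$ contributes at most a multiple of $\tau^{1/2}\sum_p\min(2^p,\tau)^{1/2}\tau_p^{-1}\lesssim1$.

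Corollary \ref{Solve} now gives $u=u_0+u_1\in\Sol$ with $u_1$ of type $(a,s)$. In the same way we get $v=v_0+v_1\in\tilde\Sol$ with $v_1$ of type $(-a,s')$, where $s_j'=-\frac12$ and $s_i'=L$ for $i\neq j$. The functions $u_0,v_0$ have the same types with the $j$-th exponents raised by $\frac12$. With $R=\tau^{1/l}$, so that $R^P=\tau^q$, Lemma \ref{Flux} gives
\begin{equation}\label{Split}
\omega_j(u,v)=\omega_j^R(u_0,v_0)+o(\tau^{1+q}),\qquad\omega_i(u,v)=O(\tau^{1+2L})\quad(i\ne j).
\end{equation}
We show that $|\omega_j^R(u_0,v_0)|\gtrsim\tau^{1+q}$ for a suitable $q$. This contradicts (\ref{Green}).

\emph{Case $l\ge2$.} Here $R\le\sqrt\tau$. For $|\zeta|\lesssim\sqrt{|n|}$, the series expansions of $J_m$ and $Y_m$ give
$$Z_n(\zeta)=\zeta^n\big(e^{-|\zeta|^2/4n}+o(1)\big),\qquad\nabla Z_n(\zeta)=\nabla(\zeta^n)\,e^{-|\zeta|^2/4n}+o\big(|n||\zeta|^{n-1}\big).$$
For $r\asymp R$, we have $(\zeta/\tilde\zeta)^n=e^{n\beta x^{-l}}+o(1)$, and the product of the two Gaussian factors tends to $1$. Hence
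$$u_0\partial_rv_0-v_0\partial_ru_0=-\frac{2n}r\Big(x^Pe^{n\beta x^{-l}}+o(R^P)\Big).$$
Integrating in the angle, we obtain
$$\omega_j^R(u_0,v_0)=-4\pi n\,\frac{(n\beta)^q}{q!}+o(\tau^{1+q}).$$

\emph{Case $l=1$.} Here $R=\tau$, $P=q$ and $\beta=b_0-\tilde b_0$. For $r\asymp\tau$, we have $\zeta=x+b_0+O(1/\tau)$. By interior estimates on unit discs, the derivatives of $Z_{n+P}$ and $Z_{-n}$ obey the same $L^2$ bounds there as the functions themselves. So replacing $\zeta,\tilde\zeta$ by $x+b_0$, $x+\tilde b_0$ changes $\omega_j^R(u_0,v_0)$ by $O(\tau^q)$.

We are left with the flux of two exact solutions of the Helmholtz equation. Graf's addition formula \cite[\S11.3]{Wa} expands the first one about the centre of the second. Only the term with angular dependence $e^{in\theta}$ contributes, and its coefficient has modulus $|J_P(|\beta|)|$. Since $t(J_mY_m'-J_m'Y_m)=2/\pi$, the flux has modulus $4|J_P(|\beta|)|$ times the product of the normalizing constants of $Z_{n+P}$ and $Z_{-n}$. For either sign of $n$, this product is $\asymp\tau^{1+P}$. It remains to choose $q=P$ so large that $J_P(|\beta|)\ne0$.
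\end{proof}

\subsection{The inverse problem for the conformal structure}

\begin{proof}[Proof of Proposition \ref{Conf}]
For $j\in J$, we identify the $j$-th ends by $\zeta_j=\tilde\zeta_j$. By Lemma \ref{Jets}, this differs from the identification through $x$ by $O(r^{-\infty})$, with all derivatives. So (\ref{Corr}) remains true, and $\omega_j$ is also the limit of the fluxes $\omega_j^R$ formed in the coordinate $\zeta_j$. In this coordinate the two equations read $(\Delta_\zeta+Q)u=0$ and $(\Delta_\zeta+\tilde Q)v=0$, with $Q-\tilde Q=O(r^{-\infty})$.

Let $\A$ be the algebra of meromorphic functions on $X$ without poles in $M$, and define $\tilde\A$ in the same way.

\emph{Step 1: single valued exponentials.} Since $a\in\Z^N$ and $\sum a_j=0$, there is a smooth map $\theta_0:M\to\R/2\pi\Z$ equal to $a_j\arg\zeta_j$ near $p_j$. The closed form $\mathrm{Im}\,dF-d\theta_0$ has compact support. We write it as $d\varrho+\sum_ix_i\,d\theta_i$, where $x_i\in\R$, $\varrho\in C_c^\infty(M)$, and the $d\theta_i$ represent an integral basis of $H_c^1(M)$. The maps $\theta_i:M\to\R/2\pi\Z$ can be taken to vanish near the $p_j$ and to be locally constant near the critical points of $\ph$.

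By Dirichlet's approximation theorem, there are a sequence of integers $\tau\to\infty$ and integers $n_i=n_i(\tau)$ with $\tau x_i-n_i\to0$. We choose a sequence which works for both surfaces, and we put
$$\Lambda=\exp\Big(\tau\ph+i\tau(\theta_0+\varrho)+i\sum_in_i\theta_i\Big).$$
Then $\Lambda=e^{\tau c_j}\zeta_j^{\tau a_j}$ in a fixed neighbourhood of $p_j$. Moreover $d\Lambda/\Lambda-\tau\,dF$ tends to zero in $C^\infty$, and it is supported in a fixed compact set free of critical points.

\emph{Step 2: solutions with prescribed amplitude.} Let $A\in\A$. Take all the $s_j$ equal to a number larger than $|\chi|$ and than the orders of the poles of $A$, and let $\E=\E_{\tau a,s}$. Put $u_0=(1-\psi_R)A\Lambda$, where $R=R(\tau)$ tends to infinity slowly. Then $\|Hu_0/\vartheta\|_\E=o(\tau^{1/2})$, for the following reasons.
\begin{itemize}
\item The term $\Delta_g(A\Lambda)$ is $o(\tau)e^{\tau\ph}$, and it is supported in a fixed compact set where $\vartheta\asymp1$.
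\item The commutator with $\psi_R$ contributes $\tau^{1/2}$ times a negative power of $R$.
\item The term $(V-1)u_0$ contributes $O(\tau^{-1/2}R^C)$ in the ends. On a compact set it contributes at most a multiple of $\tau^{1/2}\|(1+\tau|d\ph|)^{-1}\|_{L^2}$, which is $o(\tau^{1/2})$ by dominated convergence.
\end{itemize}
Corollary \ref{Solve} gives $u\in\Sol$ of type $(a,s)$ with $\|u-u_0\|_\E^*=o(\tau^{1/2})$. By (\ref{Interior}),
$$u/\Lambda\to A,\qquad\nabla u/(\tau\Lambda)\to A\nabla F\qquad\text{in }L^2_{\rm loc}(M).$$
Likewise, each $B\in\tilde\A$ gives $v\in\tilde\Sol$ with $v\tilde\Lambda\to B$ and $\tau^{-1}\tilde\Lambda\nabla v\to-B\nabla\tilde F$.

For $j\notin J$, the flux $\omega_j(u,v)$ is exponentially small by Lemma \ref{Flux}. For $j\in J$, we fix a large $R_1$. By (\ref{Type}),
$$\omega_j-\omega_j^{R_1}=\int\psi_{R_1}(Q-\tilde Q)uv=O(1).$$
Since $\Lambda=\tilde\Lambda$ and $dF=d\tilde F=a_j\,d\zeta_j/\zeta_j$ in this end, $\omega_j/\tau$ tends to $-2a_j\int_0^{2\pi}AB\,d\theta$, the integral being taken over a circle. Hence (\ref{Green}) becomes
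\begin{equation}\label{Res}
\sum_{j\in J}\mathrm{Res}_{p_j}(AB\,dF)=0\qquad\text{for all }A\in\A,\ B\in\tilde\A .
\end{equation}

\emph{Step 3: the two algebras coincide.} Suppose that some index $i$ is not in $J$. By the Riemann--Roch theorem, there is $B\in\tilde\A$, with its only pole at $\tilde p_i$, which equals $1$ at one point $\tilde p_j$, $j\in J$, and $0$ at the others. With $A=1$ this contradicts (\ref{Res}). Thus $J=\{1,\dots,N\}$.

We use the following form of Serre duality (see \cite[\S17]{Fo}). Germs of meromorphic $1$-forms at the $\tilde p_j$, whose residue pairing with every $B\in\tilde\A$ is zero, are the germs of one meromorphic form on $\tilde X$ which is holomorphic on $\tilde M$. Indeed, if their poles have order at most $m$, they define a linear form on $H^1(\tilde X,\mathcal O(-m\sum\tilde p_j))$.

By (\ref{Res}), this applies to the germs $A\,d\tilde F$. So the germs of $A$ extend to a meromorphic function $\tilde A$ on $\tilde X$ such that $\tilde A\,d\tilde F$ is holomorphic on $\tilde M$. The same argument for the powers of $A$ shows that $\tilde A^m\,d\tilde F$ is holomorphic on $\tilde M$ for every $m$. Therefore $\tilde A\in\tilde\A$. Since (\ref{Res}) is symmetric in the two surfaces, $A\mapsto\tilde A$ is an isomorphism from $\A$ onto $\tilde\A$.

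These are the coordinate rings of the smooth affine curves $M$ and $\tilde M$. So there is a biholomorphism $\Theta:M\to\tilde M$ with $\tilde A\circ\Theta=A$ for all $A\in\A$. As $\tilde\A$ separates points, $\Theta=\tilde\zeta_j^{-1}\circ\zeta_j$ near $p_j$. Lemma \ref{Jets} gives the stated behaviour at infinity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Let $\Theta$ be given by Proposition \ref{Conf}. Then $\Theta^*\tilde g=\varkappa g$ with $\varkappa=1+O(r^{-\infty})$. Define $V^\sharp=O(r^{-\infty})$ by $1-V^\sharp=\varkappa\,(1-\tilde V\circ\Theta)$. For $u\in\Sol$, the function $\tilde u\circ\Theta$ solves $(-\Delta_g+V^\sharp-1)(\tilde u\circ\Theta)=0$, and it differs from $u$ by an element of $\B_0^*$. Proposition \ref{PropPot} gives $V^\sharp=V$, that is, $(1-V)g=\Theta^*\big((1-\tilde V)\tilde g\big)$.
\end{proof}

\section{An open problem}\label{Open}

The examples of \cite{GN} and Theorem \ref{Main} leave out the case of exactly two ends. By Proposition \ref{Conf}, the question is then whether $S(k)$ determines a rapidly decreasing potential on a known surface. In the proof of Proposition \ref{PropPot}, the plane $\Pi$ has to be replaced by a line, and the finite set $Z$ becomes a level curve of $\ph_a$. One still obtains a solution $h$ on each side of this curve, but we have no argument that rules out a jump across it. We also do not know whether Theorem \ref{Pot} holds for all short range potentials, without the last inequality in (\ref{Decay}).

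\end{document}
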